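# Sharp non-crossing asymptotics for polymers and geodesics in the KPZ universality class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Directed polymers in a common random environment tend to overlap, so several polymers with nearby endpoints rarely stay disjoint. Using the replica method, De Luca and Le Doussal predicted that every moment of the non-crossing probability of two continuum polymers of length $t$ decays like $1/t$, with explicit constants. At zero temperature, Hammond conjectured that $k$ disjoint geodesics join two intervals of length $\varepsilon$ with probability $\varepsilon^{(k^2-1)/2+o(1)}$. We prove both statements in stronger forms. For $k$ continuum polymers with coinciding endpoints, the moment of order $\nu>0$ is asymptotic to $\kappa_k\Gamma(\nu)^{k^2}\Gamma(k\nu)^{-1}t^{-(k^2-1)/3}$, where $\kappa_2=1$. In the directed landscape, the probability of $k$ disjoint geodesics is asymptotic to a constant times $\varepsilon^{(k^2-1)/2}$. The proof adapts the method behind the BK inequality of Ganguly, Hegde and Zhang, in which part of a line ensemble is treated as a smaller system reweighted by a monotone factor.

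## 1. Introduction and main results

### 1.1. Background on disjoint geodesics at zero temperature

Coalescence of geodesics is a basic feature of last passage percolation (LPP), and the rate at which it fails governs much of the fractal geometry of the Kardar–Parisi–Zhang (KPZ) universality class. For scaled Brownian LPP, Hammond [Ham20] proved that $k$ disjoint geodesics join two intervals of length $\varepsilon$ with probability at most $\varepsilon^{(k^2-1)/2-o(1)}$. He conjectured that this exponent is correct for every $k$.

His argument shows that disjoint geodesics force the top $k$ curves of a line ensemble to nearly touch. A lower bound requires a converse. The case $k=2$ was settled by Basu, Ganguly and Hammond [BGH21], and Dauvergne's classification of geodesic networks [Dau23] contains closely related information for up to three geodesics. We are not aware of an earlier lower bound for general $k$.

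### 1.2. Non-crossing probabilities in positive temperature

In positive temperature one fixes the environment, samples $k$ independent polymers, and asks for the probability that they avoid each other. This probability is itself random. For polymers of length $t$ it is typically exponentially small in $t^{1/3}$, but its moments are dominated by rare environments in which it is of order one.

For two continuum polymers, De Luca and Le Doussal [DL15, DL16] used the replica Bethe ansatz to predict the asymptotics of all integer moments, and from these the tail of the distribution. The first moment is exactly computable, and a rigorous form of that identity appears in [DS26a]. The other moments depend on events of probability about $1/t$, which convergence of the KPZ line ensemble to the Airy line ensemble does not detect.

### 1.3. The polymer, its line ensemble, and two diffusions

Let $Z(x,y)=Z_t(x,y)$ solve the stochastic heat equation
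$$\partial_tZ=\tfrac12\partial_y^2Z+\xi Z,\qquad Z_0(x,\cdot)=\delta_x,$$
where the same space-time white noise $\xi$ is used for all $x$ [AKQ14, AJRS22]. For $x_1<\dots<x_k$ and $y_1<\dots<y_k$, put
$$q_t(\mathbf x,\mathbf y)=\frac{\det[Z(x_a,y_b)]_{a,b=1}^k}{\prod_{a}Z(x_a,y_a)}.\tag{1.1}$$
By the Karlin–McGregor formula (see [OW16]), this is the probability, given $\xi$, that independent polymers from $(x_a,0)$ to $(y_a,t)$ are pairwise disjoint.

Write $\Delta(\mathbf x)=\prod_{a<b}(x_b-x_a)$. By [LW20], almost surely each function
$$M_n(\mathbf x;\mathbf y)=\frac{\det[Z(x_a,y_b)]_{a,b=1}^n}{\Delta(\mathbf x)\Delta(\mathbf y)}$$
extends to a continuous, strictly positive function on $\mathbb R^n\times\mathbb R^n$. Inside $M_n$, the symbol $x^j$ means $j$ copies of $x$. With $M_0=\tau_0=1$, set
$$\tau_n(x,y)=\Big(\prod_{j<n}j!\Big)^2M_n(x^n;y^n),\qquad H_n(x,y)=\log\frac{\tau_n(x,y)}{\tau_{n-1}(x,y)}.$$
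The curves $H_n(0,\cdot)$ form the KPZ line ensemble. The non-crossing probability for coinciding endpoints is
$$p_k(t)=\frac{\tau_k(0,0)}{Z(0,0)^k}=\Big(\prod_{j<k}j!\Big)^2\lim_{\mathbf x,\mathbf y\to0}\frac{q_t(\mathbf x,\mathbf y)}{\Delta(\mathbf x)\Delta(\mathbf y)}.$$

Let $\mathbb R^k_>=\{z:z_1>\dots>z_k\}$. Define $\psi_\infty(z)=\prod_{i<j}\frac{z_i-z_j}{j-i}$ on $\mathbb R^k_>$, and $\psi_\infty=0$ elsewhere. Its positive temperature analog is the Whittaker function
$$\psi_1(z)=\int e^{-\mathcal U}\prod_{1\le i\le j<k}dz_{j,i},\qquad \mathcal U=\sum_{1\le i\le j<k}\big(e^{z_{j,i}-z_{j+1,i}}+e^{z_{j+1,i+1}-z_{j,i}}\big),\tag{1.2}$$
where $z_{k,i}=z_i$. The equation $dX=dB+\nabla\log\psi_\beta(X)\,ds$ defines the Whittaker diffusion when $\beta=1$ and Dyson Brownian motion when $\beta=\infty$.

Let $\mathbb M_\beta$ be the following $\sigma$-finite measure on paths $X:\mathbb R\to\mathbb R^k$. Choose $X(0)=z$ on $\{z_1=0\}$ according to $\psi_\beta(z)^2\,dz_2\cdots dz_k$, and run independent copies of the diffusion forward and backward in time.

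### 1.4. Main results

Throughout, $k\ge2$.

**Theorem 1.1.** *There is $\kappa_k\in(0,\infty)$ such that, for every real $\nu>0$,*
$$\lim_{t\to\infty}t^{(k^2-1)/3}\,\mathbb E\big[p_k(t)^\nu\big]=\kappa_k\,\frac{\Gamma(\nu)^{k^2}}{\Gamma(k\nu)}.$$
*Moreover $\kappa_2=1$, and for every $r>0$,*
$$\lim_{t\to\infty}t\,\mathbb P\big(p_2(t)>r\big)=\int_r^\infty4K_0(2\sqrt p)^2\,\frac{dp}{p},$$
*where $K_0$ is the modified Bessel function.*

For $k=2$ and integer $\nu$, this is the prediction of [DL16], whose time variable is half of ours. The same exponent governs distinct endpoints.

**Theorem 1.2.** *For fixed $x_1<\dots<x_k$, $y_1<\dots<y_k$ and $\nu>0$, the quantity $t^{(k^2-1)/3}\,\mathbb E[q_t(\mathbf x,\mathbf y)^\nu]$ converges to a limit in $(0,\infty)$ as $t\to\infty$.*

Let $\mathcal L$ be the directed landscape [DOV22]. Let $\mathsf{Disj}_k(\varepsilon)$ be the event that there are $k$ pairwise disjoint geodesics from $[0,\varepsilon]\times\{0\}$ to $[0,\varepsilon]\times\{1\}$.

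**Theorem 1.3.** *There is $c_k\in(0,\infty)$ such that*
$$\mathbb P(\mathsf{Disj}_k(\varepsilon))=(c_k+o(1))\,\varepsilon^{(k^2-1)/2}\qquad\text{as }\varepsilon\to0.$$
*In Brownian LPP with $n$ lines, scaled to converge to $\mathcal L$, the lower limit as $n\to\infty$ of the corresponding probability is at least $(c_k+o(1))\varepsilon^{(k^2-1)/2}$.*

Together with the upper bound of [Ham20], this proves Hammond's conjecture.

All three theorems rest on a more technical result, which describes the line ensembles when their top $k$ curves nearly touch. For a family of curves $h$, write $\operatorname{gap}(h)=(h_j-h_{j+1})_{j<k}$. Fix $L>0$. Call a Borel function $F$ on $C([-L,L],\mathbb R^{k-1})$ *admissible* if, for some $\alpha,C>0$,
$$0\le F(d)\le C\exp\Big(\sum_{j<k}\big(-\alpha\,d_j(0)^++C\,d_j(0)^-\big)+C\operatorname{osc}(d)\Big),$$
where $\operatorname{osc}(d)=\max_{j,s}|d_j(s)-d_j(0)|$. We abbreviate $\int F(\operatorname{gap}X)\,d\mathbb M_\beta$ to $\mathbb M_\beta[F]$.

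Let $\mathcal P$ be the parabolic Airy line ensemble, and put $\mathfrak h^\infty_n(x)=2^{-1/3}\mathcal P_n(2^{-1/3}x)$.

**Theorem 1.4.** *There is $\kappa_k\in(0,\infty)$ such that the following hold for all admissible $F$.*

1. *If $F$ is continuous, then $\displaystyle\lim_{t\to\infty}t^{(k^2-1)/3}\,\mathbb E\,F\big(\operatorname{gap}H(0,\cdot)\big)=\kappa_k\,\mathbb M_1[F]$.*
2. $\displaystyle\lim_{T\to\infty}T^{(k^2-1)/2}\,\mathbb E\,F\big(T^{1/2}\operatorname{gap}\mathfrak h^\infty(\cdot/T)\big)=\kappa_k\,\mathbb M_\infty[F]$.

**Remark 1.5.** We do not evaluate $\kappa_k$ in closed form for $k\ge3$. Part (2) characterizes it through the Airy point process $\lambda_1>\lambda_2>\cdots$:
$$\mathbb P(\lambda_1-\lambda_k\le2^{1/3}r)\sim\kappa_k\,r^{k^2-1}\int_{0=z_1>\dots>z_k>-1}\psi_\infty(z)^2\,dz\qquad\text{as }r\to0.$$
For $k=2$ this gives $\mathbb P(\lambda_1-\lambda_2\le r)\sim r^3/6$, in agreement with [PS14].

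### 1.5. Ideas of proofs

Ganguly, Hegde and Zhang [GHZ25] prove their BK inequality in two steps.

- They telescope the Desnanot–Jacobi identity to express partition functions through two line ensembles joined at a corner [GHZ25, Proposition 2.10 and Lemma 2.13]. They credit the zero temperature form of this identity to Dauvergne.
- They show that, given the top curve, the remaining curves form a smaller system reweighted by a monotone factor [GHZ25, Corollary 2.16].

We apply the second step from the other side. After the lower curves are integrated out, the top $k$ curves form a $k$-particle system reweighted by a factor $\Psi$ which is increasing in the $k$th curve. Exact asymptotics need more than the one-sided bound that the FKG inequality supplies in [GHZ25]. We therefore combine monotonicity with log-concavity, whose use for line ensembles follows Wu [Wu24].

Together, these two properties make $\log\Psi$ locally Lipschitz, uniformly as $t\to\infty$. So $\Psi$ cannot see the small-scale structure of a near touch, and it only contributes the constant $\kappa_k$. At zero temperature, densities of this kind were studied by Dauvergne [Dau24]. The long-time behavior of the $k$-particle system alone was studied by Katori [Kat12].

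The first step then converts near touching into disjointness. Continuum representations of this type for the Airy and KPZ sheets are the subject of work of Dauvergne and Syed [DS26b], and we claim no novelty for the representation itself. We need a version truncated after $k$ curves, with an error bound, and we prove it directly.

### 1.6. Organization of paper

Section 2 collects the inputs. Section 3 studies the reweighting and proves Theorem 1.4. Section 4 proves the truncated identity, and Section 5 deduces Theorems 1.1–1.3. Two routine proofs are deferred to Appendix A.

**Notation.** We write $N=k(k-1)/2$ and $x^\pm=\max(\pm x,0)$. The symbol $\mathbf 1$ denotes a vector, function or tuple all of whose entries equal $1$, and $\|\cdot\|$ is the supremum norm. Constants $C,c>0$ may depend on $k$ and may change between lines.

## 2. Inputs and tools

### 2.1. The two diffusions

We use Prékopa's theorem that marginals of log-concave functions are log-concave. It also applies to the Wiener integrals below, by piecewise linear approximation and dominated convergence. In particular $\psi_1$ is log-concave.

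Put $V_1(z)=\sum_{i<k}e^{z_{i+1}-z_i}$. Let $V_\infty$ be $0$ on $\mathbb R^k_>$ and $\infty$ elsewhere. On $[0,s]$, the diffusion started from $z$ has density
$$e^{-\int_0^sV_\beta(B)}\,\psi_\beta(B(s))/\psi_\beta(z)\tag{2.1}$$
with respect to standard Brownian motion $B$ started from $z$. For $\beta=1$ see [OC12].

The O'Connell–Yor ensemble $X^{(n)}$ is defined by
$$X^{(n)}_1(s)+\dots+X^{(n)}_j(s)=\log\int e^{\text{energy}},$$
where the integral runs over $j$-tuples of disjoint up-right paths across $n$ independent Brownian motions on $[0,s]$. By [OC12, Theorem 3.1 and its proof], $X^{(n)}$ is an $n$-particle Whittaker diffusion on $(0,\infty)$. On compact subintervals, it is a weak limit of such diffusions started from deterministic points.

We also use Stade's identity ([Sta02]; see also [OSZ14]): for $\nu>0$,
$$\int_{\mathbb R^k}e^{-e^{z_1}}e^{\nu\sum_iz_i}\psi_1(z)^2\,dz=\Gamma(\nu)^{k^2}.\tag{2.2}$$

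The next lemma is proved in Appendix A.

**Lemma 2.1.** *Let $\beta\in\{1,\infty\}$, and let $X^z$ be the diffusion started from $z$.*

1. *For every $A>0$, we have $\psi_\beta(a)\le C_A(1+|a|)^N\exp(-A\sum_i(a_{i+1}-a_i)^+)$. As $r\to\infty$, $r^{-N}\psi_\beta(ra)\to\psi_\infty(a)$ locally uniformly on $\mathbb R^k_>$.*
2. *For $s\ge1$, the density of $X^z(s)$ at $a$ is at most $Cs^{-k^2/2}\psi_\beta(a)^2$.*
3. *As $T\to\infty$, $T^{-1/2}X^z(T\cdot)$ converges in law on $[0,1]$ to Dyson Brownian motion started from $0$. For $T\ge1$ and $\lambda>0$,*
$$\mathbb E\exp\Big(\lambda T^{-1/2}\sup_{[0,T]}|X^z|\Big)\le C_\lambda\,e^{\lambda|z|/\sqrt T}.$$

### 2.2. The continuum objects

Define
$$\mathfrak h^t_n(x,y)=t^{-1/3}\big(H_n(t^{2/3}x,t^{2/3}y)+t/24\big).$$
Convergence of processes below is in law and locally uniform, jointly for any finite number of curves.

**(I1) Symmetries** [AKQ14, AJRS22]. The field $Z(y,x)$ has the same law as $Z(x,y)$. The field $Z(x,y)e^{(x-y)^2/2t}$ is stationary under all translations of $\mathbb R^2$, and its logarithm is integrable.

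**(I2) Approximation** [CH16, Nic21, LW20]. For each $t$ there are affine functions $\ell_n$ such that $(X_i^{(n)}(\sqrt{tn}+\cdot)-\ell_n)_i$ converges to $(H_i(0,\cdot))_i$ as $n\to\infty$.

**(I3) Long-time limits.** As $t\to\infty$, $\mathfrak h^t(0,\cdot)$ converges to $\mathfrak h^\infty$ [Wu21, AH23]. Also $\mathfrak h_1^t(x,y)$ converges to $2^{-1/3}\mathcal L(2^{-1/3}x,0;2^{-1/3}y,1)$ [Wu23]. The curves of $\mathfrak h^\infty$ are strictly ordered and have the Brownian Gibbs property [CH14]. The variable $\sup\mathfrak h_1^\infty$ has a scaled GOE Tracy–Widom law [Joh03], so it lies below any given level with positive probability.

**(I4) Regularity** ([Wu24]; see [GHZ25, Lemma A.5]). Uniformly in $n$ and $t$, the increment of $H_n(0,y)+y^2/2t$ over a given interval of length $\ell$ exceeds $K\sqrt\ell$ in absolute value with probability at most $Ce^{-cK^2}$.

By (I1), the same bound holds in either variable of $H_n(x,y)+(x-y)^2/2t$. Chaining then gives, for $0<L\le t^{2/3}$,
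$$\mathbb P\Big(\sup_{[0,L]^2}|H_n-H_n(0,0)|>K\sqrt L\Big)\le Ce^{-cK^2}.\tag{2.3}$$
With (I3), it also shows that each $\mathfrak h_n^t$ is tight on $[0,1]^2$ as $t\to\infty$.

**(I5) Shift invariance.** Let $U,U'\subset\mathbb R^2$ be finite and let $\sigma\in\mathbb R$. Suppose that $x<x'$ and $y>y'$ whenever $(x,y)\in U\cup(U+(\sigma,\sigma))$ and $(x',y')\in U'$. Then
$$(Z|_{U+(\sigma,\sigma)},Z|_{U'})\overset d=(Z|_U,Z|_{U'}).$$
This is Dauvergne's extension [Dau22, Theorems 1.2 and 1.10] of [BGW22]. It passes from the log-gamma polymer to $Z$ through the intermediate disorder limit [GHZ25, Lemma 4.1].

**(I6) Geodesics** [Bha24, Dau23]. Almost surely, the restriction of any geodesic of $\mathcal L$ to a closed interval in the interior of its time domain is the unique geodesic between its endpoints.

## 3. The top curves as a reweighted smaller system

### 3.1. The reweighting factor

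Let $\mathbb W_n$ be the $\sigma$-finite law of standard Brownian motion $[-1,1]\to\mathbb R^n$ whose value at $0$ is distributed by Lebesgue measure. Put
$$w_T(f,g)=\exp\Big(-T\int_{-1}^1e^{\sqrt T(g-f)}\Big).$$

A *finite ensemble at scale $T$* is a random family of $n>k$ curves with law
$$\varphi_-(h(-1))\,\varphi_+(h(1))\prod_{i<n}w_T(h_i,h_{i+1})\;\mathbb W_n(dh).$$
Here $\varphi_\pm$ are positive and log-concave, $\varphi_-$ has Gaussian decay, and $\varphi_+$ grows at most exponentially.

**Lemma 3.1.** *The top $k+1$ curves of $\mathfrak h^t(0,\cdot)$ on $[-1,1]$ are a weak limit of the top $k+1$ curves of finite ensembles at scale $T=t^{2/3}$.*

*Proof.* Consider a Whittaker diffusion started from a point, viewed on an interval of length $2T$ inside $(0,\infty)$. By (2.1), its density is the product of the interaction weight, the killed heat kernel at the left end, and a multiple of $\psi_1$ at the right end. Both boundary factors are log-concave by Prékopa's theorem, and they have the required decay and growth.

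Subtracting a common affine function from all curves preserves the interaction. It changes the boundary factors only by translations and log-affine terms. Diffusive rescaling now gives a finite ensemble, and (I2) completes the proof. ∎

For a finite ensemble, $a,b\in\mathbb R^k$ and $f\in C[-1,1]$, define
$$\Psi(a,b,f)=\int\varphi_-(a,g(-1))\,\varphi_+(b,g(1))\,w_T(f,g_{k+1})\prod_{k<i<n}w_T(g_i,g_{i+1})\;\mathbb W_{n-k}(dg),$$
where $g=(g_{k+1},\dots,g_n)$. The endpoint values of $f$ need not equal $a_k$ and $b_k$.

The function $\Psi$ is positive and finite. It is **jointly log-concave** and **nondecreasing in $f$**. Writing $\Psi[h]=\Psi(h(-1),h(1),h_k)$, the top $k$ curves have law
$$\Psi[h]\prod_{i<k}w_T(h_i,h_{i+1})\;\mathbb W_k(dh).\tag{3.1}$$

### 3.2. Regularity of the reweighting

Let $\mathcal O=\mathbb R^k_>\times\mathbb R^k_>\times C[-1,1]$.

**Proposition 3.2.** *Consider finite ensembles at scales $T_m\to\infty$ whose top $k+1$ curves converge in law to those of $\mathfrak h^\infty$. Let $\Psi_m$ be their reweighting factors.*

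1. *For all large $m$, all $u\in\mathbb R$ and all $\omega\in\mathbb R^k\times\mathbb R^k\times C[-1,1]$,*
$$\Psi_m(\omega+u\mathbf 1)\le Ce^{C\|\omega\|-c|u|}.\tag{3.2}$$
2. *Along a subsequence, $\Psi_m$ converges uniformly on compact subsets of $\mathcal O$ to a positive continuous function $\Psi_\infty$.*
3. *The top $k$ curves of $\mathfrak h^\infty$ on $[-1,1]$ have law $\Psi_\infty[h]\,1\{h_1>\dots>h_k\}\,\mathbb W_k(dh)$.*

*Proof.* **Step 1: a lower bound.** Fix a bounded open ball $U\subset\mathbb R^k_>\times\mathbb R^k_>$ and $r\in\mathbb R$. Let $\mathsf E$ be the open event that the endpoint values of the top $k$ curves lie in $U$ and that $\max h_{k+1}<r-1$.

This event has positive probability for $\mathfrak h^\infty$. Indeed, by (I3), with positive probability $\mathfrak h^\infty_{k+1}$ stays on $[-2,2]$ below both $r-1$ and all coordinates of points of $U$. Resampling the top $k$ curves on $[-2,2]$ then puts their values at $\pm1$ in $U$ with positive probability. Hence $\mathsf E$ has probability at least $c$ in the $m$th ensemble, for all large $m$.

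On $\mathsf E$ we have $w_{T_m}(r,h_{k+1})\ge\frac12$ for large $m$. Bounding by $1$ every weight that involves the top $k$ curves, we get
$$c\le\int_U\Psi_m(a,b,r)\,da\,db.$$
So every such ball contains a point at which $\Psi_m(\cdot,\cdot,r)$ is bounded below uniformly in large $m$.

Apply this to small balls around the vertices of a simplex, and use log-concavity and then monotonicity. For every compact $\mathcal K\subset\mathbb R^k_>\times\mathbb R^k_>$ and all large $m$, we obtain
$$\Psi_m(a,b,f)\ge c(\mathcal K,r)\qquad\text{whenever }(a,b)\in\mathcal K\text{ and }f\ge r.\tag{3.3}$$

**Step 2: an upper bound on a line.** Let $\rho=(k,k-1,\dots,1)$ and $\omega_0=(\rho,\rho,0)$. Let $U$ be the Euclidean ball of radius $\frac14$ about $(\rho,\rho)$.

Take Brownian bridges with endpoint values in $U+u\mathbf 1$. With probability at least $c$, they stay within $\frac13$ of $\rho+u\mathbf 1$ in each coordinate. On that event $h_k\ge u$, and the product of weights in (3.1) is at least $\frac12$ for large $m$. By monotonicity of $\Psi_m$,
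$$\mathbb P\big((h(-1),h(1))\in U+u\mathbf 1\big)\ge c\int_U\Psi_m\big((a,b,0)+u\mathbf 1\big)\,da\,db.$$

The left side has integral at most $1$ over $u\in\mathbb R$. On the right, the argument of $\Psi_m$ is the midpoint of $\omega_0+2u\mathbf 1$ and $(2a-\rho,2b-\rho,0)$, and (3.3) applies to the latter point. Therefore
$$\phi(u)=\Psi_m(\omega_0+u\mathbf 1)^{1/2}$$
has integral at most $C$.

Also $\phi$ is log-concave, and $\phi\ge c$ on $[-1,1]$ by (3.3). For each $u$ we thus have $\phi\ge\sqrt{c\,\phi(u)}$ on an interval of length one, so $\phi\le C$. The integral bound forces $\phi$ to fall below $c/2$ within a bounded distance on each side of $0$. Log-concavity now gives
$$\log\Psi_m(\omega_0+u\mathbf 1)\le C-c|u|.$$

**Step 3: the global bound.** By (3.3), $\log\Psi_m\ge-C$ on a ball of some fixed radius $\eta$ about $\omega_0$. For $v\ne0$, put $\lambda=\eta/(\eta+\|v\|)$. Then
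$$\omega_0+\lambda u\mathbf 1=\lambda(\omega_0+v+u\mathbf 1)+(1-\lambda)\big(\omega_0-\eta v/\|v\|\big).$$
Concavity and Step 2 give $\lambda\log\Psi_m(\omega_0+v+u\mathbf 1)\le C-c\lambda|u|$. Dividing by $\lambda$ proves (3.2).

**Step 4: compactness.** By (3.2) and (3.3), the concave functions $\log\Psi_m$ are, for large $m$, uniformly bounded on a ball about each point of $\mathcal O$. They are therefore uniformly Lipschitz on the ball of half the radius. Since $\mathcal O$ is separable, a diagonal argument proves (2).

For (3), test (3.1) against a bounded continuous function supported where $\|h\|\le R$ and all gaps are at least $1/R$. This set has finite $\mathbb W_k$-measure, so dominated convergence applies. Since $R$ is arbitrary and $\mathfrak h^\infty$ is strictly ordered, (3) follows. ∎

### 3.3. Proof of Theorem 1.4

**Reduction to finite ensembles.** For part (1), take arbitrary sequences $t_m,K_m\to\infty$, and put $T_m=t_m^{2/3}$ and $F_m=F\wedge K_m$. It suffices to prove the limit along $t_m$ with $F_m$ in place of $F$. Indeed, $K_m$ may be taken as large as we like, so monotone convergence then removes the truncation. It also suffices to prove the limit along a further subsequence of any given subsequence.

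By Lemma 3.1, choose finite ensembles at scales $T_m$ with two properties. Their top $k+1$ curves converge to those of $\mathfrak h^\infty$. And $\mathbb E F_m(T_m^{1/2}\operatorname{gap}h(\cdot/T_m))$ differs from the corresponding KPZ expectation by at most $T_m^{-k^2}$. Pass to the subsequence of Proposition 3.2.

We treat both parts together. For part (1), take $(\beta,T,\Psi,\tilde F)=(1,T_m,\Psi_m,F_m)$. For part (2), take $\beta=\infty$, any $T\to\infty$, $\Psi=\Psi_\infty$, $\tilde F=F$ and $h=\mathfrak h^\infty$.

**Change of measure.** In the law of the top $k$ curves, write
$$h(x)=u\mathbf 1+T^{-1/2}B(Tx),\qquad B(0)=z,\quad z_1=0.$$
Lebesgue measure on $h(0)$ becomes $T^{-(k-1)/2}\,du\,dz$. The interaction among the top $k$ curves becomes $\exp(-\int_{-T}^TV_\beta(B))$.

Apply (2.1) in both time directions. Since $(k-1)/2+N=(k^2-1)/2$,
$$T^{(k^2-1)/2}\,\mathbb E\,\tilde F\big(T^{1/2}\operatorname{gap}h(\cdot/T)\big)=\int\tilde F(\operatorname{gap}X)\,G_T\,d\mathbb M_\beta,\tag{3.4}$$
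where
$$X^T=T^{-1/2}X(T\cdot)|_{[-1,1]},\qquad Y_\pm=\frac{T^{N/2}}{\psi_\beta(X(\pm T))},\qquad G_T=Y_+Y_-\int_{\mathbb R}\Psi[u\mathbf 1+X^T]\,du.$$

**The limit of $G_T$.** Condition on $X|_{[-L,L]}$, and write $\mathbb E_L$ for the conditional expectation. The two outer parts of $X$ are independent diffusions. By (3.2),
$$G_T\le CY_+Y_-e^{C\|X^T\|}.$$
For $T\ge2L+2$, Lemma 2.1(2) and the identity $N+k/2=k^2/2$ give
$$\mathbb E_L\big[Y_\pm^2e^{-|X^T(\pm1)|}\big]\le CT^{N-k^2/2}\int_{\mathbb R^k}e^{-|a|/\sqrt T}\,da\le C.$$
Use conditional independence, Hölder's inequality with $\frac23=\frac12+\frac16$, and Lemma 2.1(3). This yields
$$\mathbb E_L\big[G_T^{3/2}\big]^{2/3}\le C\exp\Big(CT^{-1/2}\sup_{[-L,L]}|X|\Big).\tag{3.5}$$

Conditionally, $X^T$ converges in law to a two-sided Dyson Brownian motion $D$ with $D(0)=0$, and $D(\pm1)\in\mathbb R^k_>$ almost surely. Proposition 3.2 and Lemma 2.1(1) then give convergence in law of $G_T$. By (3.5) the variables $G_T$ are uniformly integrable, so
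$$\mathbb E_L[G_T]\longrightarrow\kappa_k:=\mathbb E\left[\frac{\int\Psi_\infty[u\mathbf 1+D]\,du}{\psi_\infty(D(-1))\,\psi_\infty(D(1))}\right]\in(0,\infty).$$

**Dominated convergence.** By (3.5), it remains to show that $F(\operatorname{gap}X)\exp(\eta\sup_{[-L,L]}|X|)$ is $\mathbb M_\beta$-integrable for some $\eta>0$.

By (2.1), on $[-L,L]$ the measure $\mathbb M_\beta$ is at most $\psi_\beta(B(-L))\psi_\beta(B(L))$ times the law of two-sided Brownian motion from $z$, integrated against $dz$. Use admissibility and Lemma 2.1(1), with $A$ large and $\eta$ small. The resulting integrand is at most
$$C\exp\Big(-c|z|+C\sup_{[-L,L]}|B-z|\Big),$$
which is integrable. Hence (3.4) converges to $\kappa_k\mathbb M_\beta[F]$.

Finally, the left side of part (2) does not involve the finite ensembles or the subsequence. So $\kappa_k$ does not depend on these choices. ∎

## 4. A truncated invariance identity

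Join the two line ensembles based at $(0,0)$ by setting, for $s\ge0$,
$$d_j(s)=(H_j-H_{j+1})(0,s),\qquad d_j(-s)=(H_j-H_{j+1})(s,0).\tag{4.1}$$

### 4.1. The law of the joined ensemble

**Lemma 4.1.** *The process $(d_j)_{j\ge1}$ has the same law as $((H_j-H_{j+1})(0,\cdot))_{j\ge1}$.*

*Proof.* Fix $s_1<\dots<s_m$ and $\delta>0$. For $\theta\in[0,1]$, let
$$P_i(\theta)=\big(\theta s_i^--i\delta,\ s_i+\theta s_i^-+i\delta\big).$$
When $i$ increases by one, the first coordinate decreases by at least $\delta$ and the second increases by at least $\delta$.

A small change of $\theta$ moves each $P_i$ slightly along the diagonal. This move is a composition of one global translation and small diagonal translations of the sets $\{P_{l+1},\dots,P_m\}$. By (I1) and (I5), each of these preserves the joint law of $Z$ on the $\delta/10$-neighborhoods of the points.

Each $H_n(P_i)$ is determined by $Z$ near $P_i$. So the joint law of $(H_n(P_i(\theta)))_{n,i}$ is the same at $\theta=0$ and $\theta=1$. Let $\delta\to0$ and use continuity. ∎

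### 4.2. The identity and its error term

For $s>0$, let $I_1(\pm s)=1$ and
$$I_n(\pm s)=\int_{s>s_1>\dots>s_{n-1}>0}\exp\Big(-\sum_{j<n}d_j(\pm s_j)\Big)\,ds_1\cdots ds_{n-1}.$$
For $x,y>0$, define
$$E(x,y)=\sum_{n=1}^kI_n(-x)\,I_n(y)\exp\Big(\sum_{j<n}d_j(0)\Big).\tag{4.2}$$
This kernel depends only on $d_1,\dots,d_{k-1}$, and $E\ge1$.

**Proposition 4.2.** *Let $\mu_j=\iint_{[0,L]^2}e^{H_{j+1}-H_j}$ and $\mu=\min_{j\le k}\mu_j$. Almost surely, for all $x,y\in(0,L]$,*
$$(1-\mu)\,Z(x,y)\le\frac{Z(x,0)Z(0,y)}{Z(0,0)}\,E(x,y)\le Z(x,y).$$

The proof uses the following one-sided formula, a continuum form of the usual geometric RSK invariance (compare [OW16]). It is proved in Appendix A. Write $m_n=M_n(0^n;0^n)$.

**Lemma 4.3.** *For $y>0$,*
$$y^{n-1}\,\frac{M_n(0^n;0^{n-1},y)}{m_{n-1}}=\frac{Z(0,y)\,I_n(y)}{(n-1)!}.$$
*The same holds with the two variables of $Z$ exchanged and with $I_n(-x)$ in place of $I_n(y)$.*

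*Proof of Proposition 4.2.* For $\mathbf a,\mathbf b\in\mathbb R^{n-1}$, the Desnanot–Jacobi identity and continuity give
$$\begin{aligned}&M_n(\mathbf a,x;\mathbf b,y)\,M_n(\mathbf a,x';\mathbf b,y')-M_n(\mathbf a,x;\mathbf b,y')\,M_n(\mathbf a,x';\mathbf b,y)\\&\qquad=(x'-x)(y'-y)\,M_{n+1}(\mathbf a,x,x';\mathbf b,y,y')\,M_{n-1}(\mathbf a;\mathbf b).\end{aligned}\tag{4.3}$$

Given a rectangle $[x,x']\times[y,y']$, put
$$\Lambda(a,b)=\log M_n\big(x^{n-a},(x')^a;\,y^{n-b},(y')^b\big),\qquad0\le a,b\le n.$$
The mixed increment of $\log\tau_n$ over the rectangle is the sum of the $n^2$ mixed second differences of $\Lambda$. By (4.3), each of these equals
$$-\log\big(1-(x'-x)(y'-y)\varrho\big)\ge0,$$
where $\varrho$ is a ratio $M_{n+1}M_{n-1}/(M_nM_n)$ with all arguments among $x,x'$ and $y,y'$.

As the rectangle shrinks, $n^2\varrho-e^{H_{n+1}-H_n}(x,y)\to0$ uniformly on compact sets. Subdividing therefore gives the integrated Toda equation of [LW16]:
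$$\log\frac{\tau_n(x,y)\,\tau_n(x',y')}{\tau_n(x,y')\,\tau_n(x',y)}=\int_x^{x'}\!\!\int_y^{y'}e^{H_{n+1}-H_n}.\tag{4.4}$$

Now fix $x,y\in(0,L]$, and define the Schur complements
$$R_n=(xy)^n\,\frac{M_{n+1}(0^n,x;0^n,y)}{m_n}>0,\qquad R_0=Z(x,y).$$
Apply (4.3) to the rectangle $[0,x]\times[0,y]$ with $\mathbf a=\mathbf b=0^{n-1}$. Using Lemma 4.3 and $(n-1)!^2\,m_n/m_{n-1}=e^{H_n(0,0)}$, we get
$$R_{n-1}-R_n=Z(x,0)\,Z(0,y)\,I_n(-x)\,I_n(y)\,e^{-H_n(0,0)}.$$
So $R_n$ decreases in $n$, and the middle term of the proposition telescopes to $Z(x,y)-R_k$.

For the same rectangle, the mixed difference of $\Lambda$ at the corner $(0,0)$ is $-\log(1-R_n/R_{n-1})$. The other mixed differences are nonnegative, so (4.4) gives $R_n/R_{n-1}\le\mu_n$. Hence, for every $j\le k$,
$$0<R_k\le R_j\le\mu_jR_{j-1}\le\mu_jZ(x,y).\qquad∎$$

## 5. From near touching to disjoint paths

### 5.1. Proof of Theorem 1.1

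We have
$$p_k(t)^\nu=\exp\Big(-\nu\sum_{j<k}(k-j)\,d_j(0)\Big),$$
which is a continuous admissible function of the gaps. By Theorem 1.4(1), the limit in question is $\kappa_k$ times
$$\int_{z_1=0}e^{\nu\sum_iz_i}\,\psi_1(z)^2\,dz_2\cdots dz_k.$$
The function $\psi_1$ is invariant under adding multiples of $\mathbf 1$. So the left side of (2.2) is this integral times $\int e^{-e^u}e^{k\nu u}\,du=\Gamma(k\nu)$. This proves the moment formula.

To find $\kappa_2$, we recover the first moment identity of [DL15, DS26a]. Take expectations in (4.4) with $n=1$ on $[0,1]^2$. By (I1), the left side has mean $1/t$ and the integrand is stationary. Thus $\mathbb Ep_2(t)=1/t$, and so $\kappa_2=1$.

For $k=2$, formula (1.2) gives $\psi_1(z)=2K_0(2\sqrt p)$ with $p=e^{z_2-z_1}$. The tail formula follows by bounding $1\{p>r\}$ above and below by continuous admissible functions. ∎

### 5.2. Proof of Theorem 1.2

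By (I1) we may translate $\mathbf x$ and $\mathbf y$ separately, so assume that all endpoints lie in $(0,L]$. Let $Q(d)$ be the ratio (1.1) computed with $E$ in place of $Z$, and then projected onto $[0,1]$. It is a continuous function of $d_1,\dots,d_{k-1}$ on $[-L,L]$.

**The main term.** By (4.2),
$$\det[E(x_a,y_b)]=\det[I_n(-x_a)]\,\det[I_n(y_b)]\,\exp\Big(\sum_{j<k}(k-j)\,d_j(0)\Big).$$
Also $E\ge1$ and $I_n\le C\exp(-\sum_{j<n}d_j(0)+k\operatorname{osc}(d))$. Hence
$$Q(d)\le C\exp\Big(-\sum_{j<k}(k-j)\,d_j(0)+C\operatorname{osc}(d)\Big),$$
and $Q^\nu$ is admissible.

When $d$ is constant, both determinants on the right are positive multiples of Vandermonde determinants. So $Q>0$ on a nonempty open set, which has positive $\mathbb M_1$-measure by (2.1). Lemma 4.1 and Theorem 1.4 now give
$$t^{(k^2-1)/3}\,\mathbb E[Q^\nu]\to\kappa_k\,\mathbb M_1[Q^\nu]\in(0,\infty).$$

**The error.** Since $M_2>0$, each term in the permutation expansion of (1.1) has absolute value at most $1$. Proposition 4.2 therefore gives $|q_t-Q|\le C\mu$ whenever $\mu\le\frac12$.

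Fix a large $A$, and let $\mathsf N$ be the event that $d_j(0)\le A\log t$ for all $j\le k$. Apply Theorem 1.4(1) with $k+1$ curves to
$$F(d)=\exp\Big(-\frac1{kA}\sum_{j\le k}d_j(0)^+\Big).$$
Since $F\ge1/t$ on $\mathsf N$,
$$\mathbb P(\mathsf N)\le Ct\cdot t^{-((k+1)^2-1)/3}=o\big(t^{-(k^2-1)/3}\big).$$

By (2.3), outside an event of probability $Ce^{-c\log^2t}$, each of $H_1,\dots,H_{k+1}$ stays on $[0,L]^2$ within $\log t$ of its value at the origin. If in addition $\mathsf N$ fails, then $\mu\le L^2t^{2-A}$. Taking $A$ large in terms of $k$ and $\nu$ gives
$$\mathbb E|q_t^\nu-Q^\nu|=o\big(t^{-(k^2-1)/3}\big).\qquad∎$$

### 5.3. Proof of Theorem 1.3

Call a kernel $S$ *strict on an interval* if the interval contains points $x_1<\dots<x_k$ and $y_1<\dots<y_k$ with
$$S(x_a,y_a)+S(x_b,y_b)>S(x_a,y_b)+S(x_b,y_a)\qquad\text{for all }a\ne b.\tag{5.1}$$
This is an open condition. It is unchanged by adding to $S$ a function of $x$ alone or of $y$ alone. Let $\mathsf{Str}(\varepsilon)$ be the event that $\mathcal L(\cdot,0;\cdot,1)$ is strict on $(0,\varepsilon]$.

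**Step 1: the zero temperature identity.** By tightness, take a subsequential limit $(\mathcal S_n)_{n\le k+1}$ of $(\mathfrak h_n^t)_{n\le k+1}$ on $[0,1]^2$. Couple the fields so that the convergence is almost sure.

Define $d_j$ from $\mathcal S$ as in (4.1). By Lemma 4.1 and (I3), these have the law of the gaps of $\mathfrak h^\infty$, and $\mathcal S_1$ is the rescaled landscape in (I3). Put
$$J_n(\pm s)=-\min_{s\ge s_1\ge\dots\ge s_{n-1}\ge0}\ \sum_{j<n}d_j(\pm s_j),$$
$$E^\infty(x,y)=\max_{n\le k}\Big(J_n(-x)+J_n(y)+\sum_{j<n}d_j(0)\Big).$$

Suppose $\mathcal S_j>\mathcal S_{j+1}$ throughout $[0,\ell]^2$ for some $j\le k$. Then $\mu\to0$ in Proposition 4.2 with $L=\ell t^{2/3}$. By Laplace's method,
$$\mathcal S_1(x,y)=\mathcal S_1(x,0)+\mathcal S_1(0,y)-\mathcal S_1(0,0)+E^\infty(x,y)\quad\text{on }(0,\ell]^2.\tag{5.2}$$

We bound the probability that (5.2) fails. Apply Theorem 1.4(2) with $k+1$ curves, $T=1/\ell$ and $F=\exp(-\frac1{3k}\sum_{j\le k}d_j(0)^+)$. This gives
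$$\mathbb P\big(d_j(0)\le3\sqrt\ell\log(1/\ell)\text{ for all }j\le k\big)\le C\ell^{-1}\,\ell^{((k+1)^2-1)/2}.$$
By the limit of (2.3), each $\mathcal S_n$ stays on $[0,\ell]^2$ within $\sqrt\ell\log(1/\ell)$ of $\mathcal S_n(0,0)$, except with probability $Ce^{-c\log^2(1/\ell)}$. So (5.2) fails with probability $o(\ell^{(k^2-1)/2})$.

**Step 2: asymptotics for strictness.** Let $F(d)$ be the indicator that $E^\infty$ is strict on $(0,1]$.

We first check that $F$ is admissible. Suppose (5.1) holds for $E^\infty$, and let $n_a$ attain the maximum at $(x_a,y_a)$. Each term of the maximum is a function of $x$ plus a function of $y$, so $n_a=n_b$ with $a\ne b$ would contradict (5.1). Thus some $n_a$ equals $k$. At that point the $k$th term is at least the first term, which is zero. This forces $\sum_{j<k}d_j(0)\le2k\operatorname{osc}(d)$, and admissibility follows.

Next we check that $\mathbb M_\infty[F]>0$. Take $x_a=y_a=a/k$. Let $d_j$ be even and nonincreasing on $[0,1]$, equal to $1$ on $[0,j/k]$ and to $\frac14$ on $[(j+1)/k,1]$. Then $J_n(\pm s)=-\sum_{j<n}d_j(s)$, and so
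$$E^\infty(x_a,y_b)=\max_{n\le k}\sum_{j<n}\big(1-d_j(x_a)-d_j(y_b)\big)=\frac{\min(a,b)-1}2.$$
This satisfies (5.1). Hence $F=1$ on a nonempty open set of positive gap functions, which has positive measure by (2.1).

Strictness is preserved by diffusive rescaling. Step 1 and Theorem 1.4(2), with $\ell=1/T=2^{1/3}\varepsilon$, therefore give
$$\mathbb P(\mathsf{Str}(\varepsilon))\sim c_k\,\varepsilon^{(k^2-1)/2},\qquad c_k=2^{(k^2-1)/6}\,\kappa_k\,\mathbb M_\infty[F]\in(0,\infty).\tag{5.3}$$

**Step 3: strictness and disjointness.** If geodesics from $x_a$ to $y_a$ and from $x_b$ to $y_b$ meet, exchanging their tails shows that (5.1) fails. Hence $\mathsf{Str}(\varepsilon)\subset\mathsf{Disj}_k(\varepsilon)$.

The same implication holds in Brownian LPP. Its scaled passage times converge locally uniformly to $\mathcal L(\cdot,0;\cdot,1)$ [DOV22], and strictness is an open condition. So (5.3) proves the assertion about Brownian LPP.

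Conversely, suppose the geodesics from $x_a$ to $y_a$ and from $x_b$ to $y_b$ are unique and disjoint. Geodesics from $x_a$ to $y_b$ and from $x_b$ to $y_a$ must meet. If (5.1) failed, exchanging their tails would produce intersecting geodesics from $x_a$ to $y_a$ and from $x_b$ to $y_b$, contrary to uniqueness. So (5.1) holds for this pair.

Fix $\delta>0$. On $\mathsf{Disj}_k(\varepsilon)$, restrict the $k$ geodesics to $[\eta,1-\eta]$, where they are unique by (I6). For all small $\eta$, the kernel $\mathcal L(\cdot,\eta;\cdot,1-\eta)$ is then strict on $(-\delta\varepsilon,(1+\delta)\varepsilon]$. Fatou's lemma and the translation and scale invariance of $\mathcal L$ yield
$$\mathbb P(\mathsf{Disj}_k(\varepsilon))\le\mathbb P\big(\mathsf{Str}((1+3\delta)\varepsilon)\big).$$
Apply (5.3) and let $\delta\to0$. ∎

## Appendix A. Miscellaneous proofs

### A.1. Proof of Lemma 2.1

**(1)** The case $\beta=\infty$ is immediate, so consider (1.2) with top row $a$. The terms with $j=k-1$ give
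$$\mathcal U\ge2\sum_ie^{(a_{i+1}-a_i)/2}.$$
If an entry of the array has absolute value $|a|+r$ with $r>0$, then following the appropriate diagonal to row $k$ shows that $\mathcal U\ge e^{r/k}$. Hence $\int e^{-\mathcal U/2}\le C(1+|a|)^N$, and the two estimates give the bound.

For the limit, scale the array by $r$. By dominated convergence, $r^{-N}\psi_1(ra)$ tends locally uniformly to the volume of the Gelfand–Tsetlin polytope with top row $a$, which is $\psi_\infty(a)$.

**(2)** For $\beta=\infty$, $X^z(s)$ is the spectrum of $\operatorname{diag}(z)$ plus a Hermitian Brownian motion at time $s$. This matrix has density at most $Cs^{-k^2/2}$, and Weyl's integration formula gives the claim.

For $\beta=1$, the heat kernel of $\frac12\Delta-V_1$ is (see [OC12, Kat12])
$$C\int_{\mathbb R^k}\psi^{(\lambda)}(z)\,\overline{\psi^{(\lambda)}(a)}\;e^{-s|\lambda|^2/2}\prod_{i<j}(\lambda_i-\lambda_j)\sinh\pi(\lambda_i-\lambda_j)\,d\lambda.$$
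Here $\psi^{(\lambda)}$ is given by (1.2) with an extra factor of modulus one in the integrand, so $|\psi^{(\lambda)}|\le\psi_1$. For $s\ge1$, the kernel is thus at most $Cs^{-k^2/2}\psi_1(z)\psi_1(a)$. Now use (2.1).

**(3)** For $\beta=\infty$, the matrix representation and the Hoffman–Wielandt inequality give $|X^z-X^0|\le|z|$. Both claims follow by Brownian scaling.

For $\beta=1$, the function $\log\psi_1$ is concave. So the distance between two solutions driven by the same Brownian motion does not increase. We can therefore couple $X^z$ with the O'Connell–Yor ensemble so that
$$|X^z(s)-X^{(k)}(1+s)|\le|z-X^{(k)}(1)|.$$

The integrals defining $X^{(k)}(s)$ run over dilates by $s$ of fixed convex polytopes. Their energies are bounded by $C\sup_{[0,s]}|B|$, where $B$ is the Brownian environment. Thus, for $s\ge1$,
$$|X^{(k)}(s)|\le C\Big(1+\log s+\sup_{[0,s]}|B|\Big).$$
This gives the exponential moment bound.

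By Brownian scaling and Laplace's method, the partial sums of $T^{-1/2}X^{(k)}(1+T\cdot)$ converge in law, uniformly on $[0,1]$, to the corresponding last passage values. These are the partial sums of a Dyson Brownian motion started from $0$ [OY02]. ∎

### A.2. Proof of Lemma 4.3

Fix $x_1<\dots<x_n$ and a grid $y_j=j\delta$ with $y_J=y$. Let $\Theta_i(j)$ be the minor of $Z$ with rows $x_1,\dots,x_i$ and columns $y_j,\dots,y_{j+i-1}$, and put $\Theta_0=1$.

Let $f$ be $Z(x_n,\cdot)$ minus the linear combination of $Z(x_1,\cdot),\dots,Z(x_{n-1},\cdot)$ that makes it vanish at $y_0,\dots,y_{n-2}$. Replace the last row of $\Theta_i(j)$ by $f$, divide by $\Theta_i(j)$, and call the result $A_i(j)$. Then $A_n\equiv1$, and $A_i(0)=0$ for $i<n$.

The Desnanot–Jacobi identity gives
$$A_i(j+1)-A_i(j)=\gamma_i(j)\,A_{i+1}(j),\qquad\gamma_i(j)=\frac{\Theta_{i+1}(j)\,\Theta_{i-1}(j+1)}{\Theta_i(j)\,\Theta_i(j+1)}.$$
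Iterating,
$$\frac{f(y)}{Z(x_1,y)}=\sum_{J>j_1>\dots>j_{n-1}\ge0}\ \prod_{i<n}\gamma_i(j_i).\tag{A.1}$$

Write $\Delta_i=\Delta(x_1,\dots,x_i)$. Expressing the minors through the functions $M_i$, we have
$$f(y)=\frac{\Delta_n}{\Delta_{n-1}}\prod_{l\le n-2}(y-y_l)\cdot\frac{M_n(x_1,\dots,x_n;\,y_0,\dots,y_{n-2},y)}{M_{n-1}(x_1,\dots,x_{n-1};\,y_0,\dots,y_{n-2})}$$
and
$$\gamma_i(j)=i\,\delta\,\frac{\Delta_{i+1}\Delta_{i-1}}{\Delta_i^2}\cdot\frac{M_{i+1}M_{i-1}}{M_iM_i},$$
where each $M$ has the arguments of the corresponding minor. The factors $\Delta_i$ cancel between the two sides of (A.1).

Let $\mathbf x\to0$ and then $\delta\to0$. The remaining part of $\gamma_i(j)$ is $(1+o(1))\,\delta\,e^{-d_i(y_j)}/i$, uniformly in $j$. So the right side is a Riemann sum converging to $I_n(y)/(n-1)!$, while the left side converges to
$$\frac{y^{n-1}M_n(0^n;0^{n-1},y)}{m_{n-1}\,Z(0,y)}.$$
Transposing $Z$ gives the second statement. ∎

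## References

[AH23] A. Aggarwal and J. Huang. Strong characterization for the Airy line ensemble. arXiv:2308.11908.

[AJRS22] T. Alberts, C. Janjigian, F. Rassoul-Agha and T. Seppäläinen. The Green's function of the parabolic Anderson model and the continuum directed polymer. arXiv:2208.11255.

[AKQ14] T. Alberts, K. Khanin and J. Quastel. The continuum directed random polymer. *J. Stat. Phys.*, 2014.

[BGH21] R. Basu, S. Ganguly and A. Hammond. Fractal geometry of Airy$_2$ processes coupled via the Airy sheet. *Ann. Probab.*, 2021.

[BGW22] A. Borodin, V. Gorin and M. Wheeler. Shift-invariance for vertex models and polymers. *Proc. Lond. Math. Soc.*, 2022.

[Bha24] M. Bhatia. Duality in the directed landscape and its applications to fractal geometry. *Int. Math. Res. Not.*, 2024.

[CH14] I. Corwin and A. Hammond. Brownian Gibbs property for Airy line ensembles. *Invent. Math.*, 2014.

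[CH16] I. Corwin and A. Hammond. KPZ line ensemble. *Probab. Theory Related Fields*, 2016.

[Dau22] D. Dauvergne. Hidden invariance of last passage percolation and directed polymers. *Ann. Probab.*, 2022.

[Dau23] D. Dauvergne. The 27 geodesic networks in the directed landscape. arXiv:2302.07802.

[Dau24] D. Dauvergne. Wiener densities for the Airy line ensemble. *Proc. Lond. Math. Soc.*, 2024.

[DL15] A. De Luca and P. Le Doussal. Crossing probability for directed polymers in random media. *Phys. Rev. E*, 2015.

[DL16] A. De Luca and P. Le Doussal. Crossing probability for directed polymers in random media. II. Exact tail of the distribution. *Phys. Rev. E*, 2016.

[DOV22] D. Dauvergne, J. Ortmann and B. Virág. The directed landscape. *Acta Math.*, 2022.

[DS26a] D. Dauvergne and F. Syed. Bulk heights of the KPZ line ensemble. arXiv:2602.06876.

[DS26b] D. Dauvergne and F. Syed. Down-the-middle isometries for the Airy and KPZ sheets. arXiv:2609.26902.

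[GHZ25] S. Ganguly, M. Hegde and L. Zhang. van den Berg-Kesten–type correlation inequalities for disjoint polymers in the KPZ universality class. arXiv:2512.17823.

[Ham20] A. Hammond. Exponents governing the rarity of disjoint polymers in Brownian last passage percolation. *Proc. Lond. Math. Soc.*, 2020.

[Joh03] K. Johansson. Discrete polynuclear growth and determinantal processes. *Comm. Math. Phys.*, 2003.

[Kat12] M. Katori. Survival probability of mutually killing Brownian motions and the O'Connell process. *J. Stat. Phys.*, 2012.

[LW16] C. H. Lun and J. Warren. The stochastic heat equation, 2D Toda equations and dynamics for the multilayer process. Preprint, 2016.

[LW20] C. H. Lun and J. Warren. Continuity and strict positivity of the multi-layer extension of the stochastic heat equation. *Electron. J. Probab.*, 2020.

[Nic21] M. Nica. Intermediate disorder limits for multi-layer semi-discrete directed polymers. *Electron. J. Probab.*, 2021.

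[OC12] N. O'Connell. Directed polymers and the quantum Toda lattice. *Ann. Probab.*, 2012.

[OSZ14] N. O'Connell, T. Seppäläinen and N. Zygouras. Geometric RSK correspondence, Whittaker functions and symmetrized random polymers. *Invent. Math.*, 2014.

[OW16] N. O'Connell and J. Warren. A multi-layer extension of the stochastic heat equation. *Comm. Math. Phys.*, 2016.

[OY02] N. O'Connell and M. Yor. A representation for non-colliding random walks. *Electron. Commun. Probab.*, 2002.

[PS14] A. Perret and G. Schehr. Near-extreme eigenvalues and the first gap of Hermitian random matrices. *J. Stat. Phys.*, 2014.

[Sta02] E. Stade. Archimedean $L$-factors on $GL(n)\times GL(n)$ and generalized Barnes integrals. *Israel J. Math.*, 2002.

[Wu21] X. Wu. Convergence of the KPZ line ensemble. *Int. Math. Res. Not.*, 2023.

[Wu23] X. Wu. The KPZ equation and the directed landscape. arXiv:2301.00547.

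[Wu24] X. Wu. Applications of optimal transport to Dyson Brownian motions and beyond. Preprint, 2024.
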